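\documentclass[a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Torus}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rb}{\bar\rho}
\newcommand{\ub}{\bar u}
\newcommand{\mb}{\bar m}
\newcommand{\Ub}{\bar U}
\newcommand{\Ut}{\tilde U}
\newcommand{\rt}{\tilde\rho}
\newcommand{\uv}{\mathbf u}
\newcommand{\uvb}{\bar{\mathbf u}}
\newcommand{\uvt}{\tilde{\mathbf u}}
\newcommand{\mv}{\mathbf m}
\newcommand{\bv}{\mathbf b}
\newcommand{\rv}{\mathbf r}
\newcommand{\yv}{\mathbf y}
\newcommand{\ev}{\mathbf e}
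\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Lame}{\mathbb L}
\newcommand{\hh}{\mathsf h}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jump}[1]{[\![#1]\!]}

\title{Planar Navier--Stokes shocks with spatial oscillations:\\
stability without zero mass and instability at large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider planar viscous shocks of arbitrary strength for the three-dimensional isentropic Navier--Stokes equations, perturbed by the sum of a localized and a space-periodic function. A shock with no transverse eigenvalue in the closed right half-plane is proved to be time-asymptotically stable, without any zero-mass condition. We find its final location and the sharp decay rate of the density and the normal momentum. The spectral hypothesis is verified under an explicit inequality, which holds for all weak shocks and, if the viscosity is large enough, for a shock of any given strength. We then prove that the hypothesis cannot be dropped. For every $\gamma$-law gas whose ratio of shear to bulk viscosity is below an absolute constant, all sufficiently strong shocks are spectrally and nonlinearly unstable, although the corresponding inviscid shocks are uniformly stable.
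\end{abstract}

\section{Introduction}

The density $\rho>0$ and the momentum $\mv=\rho\uv$ of an isentropic viscous gas obey
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\dv\mv=0,\\
\p_t\mv+\dv(\mv\otimes\uv)+\nabla p(\rho)=\Lame\uv:=\mu\Delta\uv+(\mu+\lambda)\nabla\dv\uv,
\end{cases}\qquad x\in\R^3,\ t>0.
\end{equation}
We take $p(\rho)=\rho^\gamma$ with $\gamma>1$, assume $\mu>0$ and $\mu+\lambda\ge0$, and put $\nu:=2\mu+\lambda$. With $U=(\rho,\mv)$, the system is $\p_tU+\sum_i\p_iF_i[U]=0$, where
\[
F_i[U]=\big(m_i,\ u_i\mv+p(\rho)\ev_i-\mu\p_i\uv-(\mu+\lambda)(\dv\uv)\ev_i\big).
\]

After a Galilean transformation and possibly a reflection, a planar Lax shock is at rest and the gas crosses it from left to right. It is then determined by two densities $0<\rho_-<\rho_+$. Its end states $U_\pm=(\rho_\pm,\mb,0,0)$ satisfy
\begin{equation}\label{RH}
\mb=\rho_\pm u_\pm=\Big(\rho_-\rho_+\frac{p(\rho_+)-p(\rho_-)}{\rho_+-\rho_-}\Big)^{1/2},\qquad u_->c_-,\quad 0<u_+<c_+,
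\end{equation}
where $c_\pm^2=p'(\rho_\pm)$. The viscous shock $\Ub(x_1)=(\rb,\mb,0,0)$ has velocity $\uvb=\ub\ev_1$, with
\begin{equation}\label{profile}
\rb\ub=\mb,\qquad \nu\ub'=-g(\ub),\qquad g(u):=\mb(u_--u)+p(\rho_-)-p(\mb/u).
\end{equation}
The function $g$ is strictly concave and vanishes at $u_\pm$. Hence $\ub'<0$ and, with $K:=\gamma p(\rb)$,
\begin{equation}\label{profile2}
\nu\ub''=(\mb-K/\ub)\ub',\qquad |\ub^{(j)}|\le C_j|\ub'|,\qquad |\ub'|\le Ce^{-c|x_1|}.
\end{equation}
We study \eqref{NS} with the data
\begin{equation}\label{ic}
U(x,0)=\Ub(x_1)+P_0(x)+Q_0(x).
\end{equation}
Here $P_0$ is a function on $\Torus^3=(\R/\mathbb Z)^3$ with zero average, and $Q_0=(\phi_0,\psi_0)\in H^3\cap L^1(\R\times\Torus^2)$.

\vspace{.2cm}

In one dimension, the stability of viscous shocks under zero-mass perturbations goes back to \cite{MN,G}. General perturbations were treated with diffusion waves in \cite{Liu,SX}, and with Green's function bounds, under a spectral hypothesis, in \cite{MZ}. For the isentropic gas, the effective velocity removes every restriction on the amplitude in the zero-mass theory \cite{VY,HH}. See \cite{HLaZ,Hum} for the strong-shock limit, and \cite{XYY,HY} for periodic perturbations.

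In several dimensions, the inviscid shocks \eqref{RH} are uniformly stable at every amplitude \cite{Majda}. For viscous shocks in the whole space, nonlinear stability follows from an Evans function condition \cite{Z}. The computations of \cite{HLyZ} support this condition up to infinite amplitude for monatomic and diatomic ideal gases. The unconditional theorems known to us, however, concern weak shocks. Wang and Wang \cite{WW} proved their stability under $H^2(\R\times\Torus^2)$ perturbations, up to a time-dependent shift whose limit is not identified. Huang and Xu \cite{HX} recently treated localized perturbations in $\R^3$ for the heat-conducting system. The work closest to ours is that of Yuan \cite{Yuan}. It proves that the solution of \eqref{NS}, \eqref{ic} converges to a translate of $\Ub$, provided that the shock is weak and the data satisfy a zero-mass condition.

\vspace{.1cm}

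One would like to remove both assumptions of \cite{Yuan}. We remove the zero-mass condition entirely, and we replace the weakness of the shock by a spectral condition that is sharp except for the neutral case. We also show that the unrestricted statement is false, since strong shocks can be unstable. To our knowledge, this is the first proof of instability of a viscous shock in a $\gamma$-law gas. There are three main points.
\begin{itemize}
\item[i)] Without zero mass, the anti-derivative of the perturbation is not in $L^2$. We use anti-derivatives only for the linearized problem. The linearized flux solves the same system as the anti-derivative, and this turns one energy estimate into sharp decay estimates for general data.
\item[ii)] The oscillations keep feeding momentum into the shock region, and an acoustic diffusion wave carries the excess away. We compute the mass of that wave in advance and put it in the ansatz. The final location is then read off with a test function transported along the incoming characteristics.
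\item[iii)] As $\rho_+/\rho_-\to\infty$, the profile splits into a pressureless layer and a much thinner layer where the density builds up. We derive a limiting dispersion relation across these layers. For vanishing shear viscosity the pressureless problem is solved by a hypergeometric function, and two terms of its series produce a positive eigenvalue.
\end{itemize}

\textbf{Outline of the paper.} Section \ref{S2} contains the ansatz and the theorems, and Section \ref{S3} the linear estimates. Stability is proved in Sections \ref{S4}--\ref{S6}, and instability in Section \ref{S7}. The construction of the unstable eigenvalue can be read on its own.

\vspace{.2cm}

\textbf{Notations.} We write $\Omega=\R\times\Torus^2$, $x_\perp=(x_2,x_3)$, $\nabla_\perp=(\p_2,\p_3)$ and $\jump\rho=\rho_+-\rho_-$. Following \cite{Yuan}, $f^\flat=\int_{\Torus^2}f\,dx_\perp$ and $f^\sharp=f-f^\flat$ are the zero and non-zero modes of $f$. For an $\R^4$-valued $V$, $V^\parallel$ denotes the first two components of $V^\flat$, and $\R^2$ is identified with $\R^2\times\{0\}\subset\R^4$. For $W=(\phi,\zeta)$ with values in $\R\times\R^3$, we set $\norm W_{s,r}=\norm\phi_{H^s(\Omega)}+\norm\zeta_{H^r(\Omega)}$. For functions on $\R$, we set
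\[
\norm f_*^2=\sup_{0<\varrho\le1}\frac1\varrho\int_{|\xi|\le\varrho}|\hat f|^2d\xi,\qquad
\langle f\rangle_t=(1+t)^{\frac14}\norm f_{L^2}+(1+t)^{\frac12}\norm f_{L^\infty}.
\]
Note that $\norm{f_0+f_1'}_*\lesssim\norm{f_0}_{L^1}+\norm{f_1}_{L^2}$, and that $|\int f|\lesssim\norm f_*$ for $f\in L^1$. Unless stated otherwise, the constants $c,C>0$ and those in $\lesssim$ and $\sim$ depend only on the shock and on $\gamma,\mu,\lambda$.

\section{Ansatz and main results}\label{S2}

The far fields are described by the following known result.

\begin{Lem}[\cite{HXY}; see {\cite[Lemma 2.1]{Yuan}}]\label{Lem-per}
If $P_0$ has zero average and is small in $H^6(\Torus^3)$, then \eqref{NS} has global periodic $H^6$ solutions $U_\pm+P_\pm$ with data $U_\pm+P_0$. The functions $P_\pm(t)$ have zero average, and $\norm{P_\pm(t)}_{W^{4,\infty}}\lesssim\norm{P_0}_{H^6}e^{-ct}$.
\end{Lem}

Let $\mathsf p(U)=m_1^2/\rho+p(\rho)$, so that $\mathsf p(U_+)=\mathsf p(U_-)$. As in \cite{Yuan}, the oscillations act on the shock through the number
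\[
\cJ=\int_0^\infty\!\!\int_{\Torus^3}\big(\mathsf p(U_++P_+)-\mathsf p(U_-+P_-)\big)\,dx\,dt.
\]
The acoustic speeds behind the shock are $a_1=u_+-c_+<0$ and $a_2=u_++c_+>0$, with eigenvectors $\rv_i=(1,a_i)$. Define
\begin{equation}\label{MX}
M=\frac1{a_2}\Big(\int_\Omega\psi_{01}\,dx-\cJ\Big),\qquad X_\infty=\frac1{\jump\rho}\Big(M-\int_\Omega\phi_0\,dx\Big).
\end{equation}
In the present frame, the zero-mass condition of \cite{Yuan} is exactly $M=0$.

\vspace{.2cm}

\textbf{Ansatz.} Let $\theta=(1+t)^{-1/2}\theta_M(y)$, with $y=(x_1-a_2(1+t))/\sqrt{1+t}$, be the self-similar solution of mass $M$ of the Burgers equation
\begin{equation}\label{burgers}
\p_t\theta+a_2\p_1\theta+\p_1\vartheta=0,\qquad \vartheta:=\frac{(\gamma+1)c_+}{4\rho_+}\theta^2-\frac\nu{2\rho_+}\p_1\theta.
\end{equation}
By the Hopf--Cole formula, $|\theta_M^{(j)}(y)|\le C_j|M|e^{-cy^2}$ for $|M|\le1$. Fix a smooth $\chi(x_1)$ equal to $0$ for $x_1\le-1$ and to $1$ for $x_1\ge1$, and set
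\begin{equation}\label{ansatz}
\Theta=\theta\,\rv_2-\frac{\vartheta}{2c_+}\,\rv_1,\qquad \cB=(1-\chi)P_-+\chi P_++\Theta.
\end{equation}
The wave $\Theta$ is Liu's diffusion wave with a second-order correction; see \cite{Liu}. Our ansatz is $\Ub(x_1-X(t))+\cB(x,t)$, with a shift $X$ chosen in Section \ref{S4}.

\vspace{.2cm}

The linearization of \eqref{NS} at $\Ub$, for the perturbation $W=(\phi,\zeta)$ of $(\rho,\uv)$, is $\p_tW=LW$. With $\hh'(\rho)=p'(\rho)/\rho$,
\[
LW=\Big(-\dv(\phi\uvb+\rb\zeta),\ -\ub\p_1\zeta-\ub'\zeta_1\ev_1-\nabla(\hh'(\rb)\phi)+\frac{\Lame\zeta}{\rb}-\frac{\phi\,\Lame\uvb}{\rb^2}\Big).
\]
By \eqref{profile}, the equation $LW=\sigma W$ is equivalent to
\begin{equation}\label{eig}
\begin{cases}
\sigma\phi+\dv(\phi\uvb+\rb\zeta)=0,\\
\sigma\rb\zeta+\mb\p_1\zeta+(\rb\zeta_1+\ub\phi)\ub'\ev_1+\nabla(p'(\rb)\phi)=\Lame\zeta.
\end{cases}
\end{equation}
We call $\sigma$ a \emph{transverse eigenvalue} if \eqref{eig} has a solution $e^{ik\cdot x_\perp}\hat W(x_1)$ with $k\in2\pi\mathbb Z^2\setminus\{0\}$ and $0\ne\hat W\in H^1(\R)$. Consider the condition
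\begin{equation}\tag{S}\label{S}
\text{there is no transverse eigenvalue with }\re\sigma\ge0.
\end{equation}
Nothing is assumed about the one-dimensional spectrum.

\begin{Thm}\label{Thm-stab}
Let $\Ub$ be a shock of any strength that satisfies \eqref{S}. There is $\e_0>0$ such that, if the data \eqref{ic} satisfy
\[
\e:=\norm{P_0}_{H^6(\Torus^3)}+\norm{Q_0}_{H^3(\Omega)}+\norm{Q_0^\parallel}_*\le\e_0,
\]
then \eqref{NS}, \eqref{ic} has a unique global solution with $U-\Ub-\cB\in C([0,\infty);H^3(\Omega))$. With $X_\infty$ given by \eqref{MX},
\begin{equation}\label{conv}
\lim_{t\to\infty}\norm{U(t)-\Ub(x_1-X_\infty)}_{W^{1,\infty}(\R^3)}=0,\qquad
\norm{(\rho^\sharp,\uv^\sharp)(t)}_{L^\infty}\lesssim\e e^{-ct}.
\end{equation}
Moreover, there is a $C^1$ curve $X(t)\to X_\infty$ such that $\norm{U(t)-\Ub(x_1-X(t))}_{W^{1,\infty}}\lesssim\e$ for all $t$, and
\begin{align}
\norm{(\rho,m_1)(t)-(\rb(x_1-X(t)),\mb)}_{L^\infty}&\lesssim\e(1+t)^{-1/2},\label{rate}\\
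\norm{(\rho,m_1)(t)-(\rb(x_1-X(t)),\mb)-\theta(t)\rv_2}_{L^\infty}&=o(t^{-1/2}).\label{sharp}
\end{align}
\end{Thm}

By \eqref{sharp}, the rate \eqref{rate} is attained precisely when $M\ne0$. The next result gives an explicit range in which Theorem \ref{Thm-stab} is unconditional.

\begin{Prop}\label{Prop-S}
Condition \eqref{S} holds if $4\pi^2\mu\nu>C_*$, where, with $K=\gamma p(\mb/u)$,
\[
C_*=\max_{u_+\le u\le u_-}\Big\{g(u)\Big(\frac{\mb}u+\frac{((\gamma+2)K/u-\mb)^2}{4K}\Big)+\frac{(\gamma+1)^2g(u)^2}{4u^2}\Big\}.
\]
The number $C_*$ depends only on $\rho_\pm$ and $\gamma$, and $C_*=O(\jump\rho^2)$ for $\rho_\pm$ in a compact subset of $(0,\infty)$.
\end{Prop}

Thus \eqref{S} holds for weak shocks with any viscosity, and for any shock with large viscosity. It does not always hold.

\begin{Thm}\label{Thm-inst}
\begin{itemize}
\item[1)] There is an absolute constant $\kappa_0>0$ with the following property. For $\gamma>1$ and $0<\mu/\nu\le\kappa_0$, there is $R_0=R_0(\gamma,\mu/\nu)$ such that every shock with
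\[
\rho_+/\rho_-\ge R_0\quad\text{and}\quad\mb\ge2\pi\nu
\]
has a real transverse eigenvalue $\sigma>0$.
\item[2)] Any shock with a transverse eigenvalue in $\{\re\sigma>0\}$ is nonlinearly unstable. Namely, there are $c_0>0$ and a smooth, exponentially decaying function $Q$ on $\Omega$, with $Q^\flat=0$, such that for all small $\e>0$ the solution with data $\Ub+\e Q$ exists up to a time $t_\e\lesssim|\log\e|$ and
\[
\norm{(\rho^\sharp,\uv^\sharp)(t_\e)}_{L^\infty}\ge c_0.
\]
\end{itemize}
\end{Thm}

\begin{Rem}
Since $\mb^2\ge\rho_-\rho_+^\gamma$, part 1) applies, for a fixed $\rho_-$, to all large $\rho_+$. The viscosities involved satisfy the physical condition $2\mu+3\lambda\ge0$. The data in part 2) have no periodic part, zero mass and vanishing anti-derivatives, and the solution leaves a fixed neighborhood of all planar functions. So the main theorem of \cite{Yuan} becomes false if its restriction on the amplitude is deleted. The instability is a viscous effect. Indeed, Majda's condition for uniform inviscid stability is $(u_+/c_+)^2(\rho_+/\rho_--1)<1$, and its left side equals $(1-p(\rho_-)/p(\rho_+))/\gamma$.
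\end{Rem}

\begin{Rem}
The norm $\norm{Q_0^\parallel}_*$ is small if either the $L^1$ norm of $Q_0^\parallel$ or, as in \cite{Yuan}, the $L^2$ norm of its anti-derivative is small. No such assumption is needed in \cite{WW}, where the limit of the shift is not determined. Unlike \cite{Yuan}, we do not track the dependence of $\e_0$ on the strength as $\jump\rho\to0$. We also do not compute $\kappa_0$, and we do not decide whether \eqref{S} holds at every amplitude under Stokes' relation $2\mu+3\lambda=0$.
\end{Rem}

\section{Preliminaries}\label{S3}

We use the standard local theory of hyperbolic--parabolic systems \cite{MN80,Z}. In particular, $L$ generates a $C_0$-semigroup on $H^1(\Omega)$. Top-order energy estimates are justified by mollification.

\subsection{Damping and non-zero modes}

The first lemma is a version of the damping estimates of \cite{MZ,Z}.

\begin{Lem}\label{Lem-damp}
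For $s\in\{1,2,3\}$ there are $\eta_0>0$ and a quadratic form $\cE_s(W)\sim\norm W_{H^s}^2$ with the following property. Let $W=(\phi,\zeta)\in C_tH^s$, with $\zeta\in L^2_tH^{s+1}$, solve
\begin{equation}\label{damp-eq}
\p_tW=LW-(\bv\cdot\nabla\phi,0)+\mathcal F,
\end{equation}
where $\bv=\bv_1+\bv_2$ and $\norm{\bv_1}_{H^3}+\norm{\bv_2}_{W^{3,\infty}}\le\eta_0$. Then
\[
\frac d{dt}\cE_s+c\norm W_{s,s+1}^2\le C\norm W_{L^2}^2+C\norm{\mathcal F}_{s,s-1}^2.
\]
\end{Lem}

\begin{proof}
Let $\varpi=\ub^n$, so that $\varpi'=-n\varpi|\ub'|/\ub$, and put
\[
\cE^a=\sum_{|\alpha|=s}\int\varpi\big(\hh'(\rb)|\p^\alpha\phi|^2+\rb|\p^\alpha\zeta|^2\big),\qquad
\cE^b=\sum_{|\alpha|=s-1}\int\p^\alpha\zeta\cdot\nabla\p^\alpha\phi.
\]
In $\frac d{dt}\cE^a$, the two principal acoustic terms add up to $-2\varpi p'(\rb)\dv(\p^\alpha\phi\,\p^\alpha\zeta)$. Integrate by parts once in this term, in the transport and viscous terms, and in the velocity source. The derivative of $\varpi$ in the density transport gives a good term proportional to $n$. All other terms that are quadratic in $\nabla^s\phi$ and do not contain $\bv$ carry a derivative of the profile. Sobolev's inequalities give $\norm{[\p^\alpha,\bv\cdot\nabla]\phi}_{L^2}\lesssim\eta_0\norm\phi_{H^s}$. Hence
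\begin{multline*}
\frac d{dt}\cE^a+(c_1n-C_1)\int\varpi|\ub'||\nabla^s\phi|^2+c_1\int\varpi|\nabla^{s+1}\zeta|^2\\
\le C_n\norm W_{s,s+1}\big(\norm W_{s-1,s}+\norm{\mathcal F}_{s,s-1}+\eta_0\norm\phi_{H^s}\big),
\end{multline*}
with $c_1,C_1$ independent of $n$. Fix $n>C_1/c_1$. Next,
\[
\frac d{dt}\cE^b=\sum_{|\alpha|=s-1}\int\big(\p^\alpha\p_t\zeta\cdot\nabla\p^\alpha\phi-\dv\p^\alpha\zeta\,\p^\alpha\p_t\phi\big)
\le-c\norm{\nabla^s\phi}_{L^2}^2+C\norm W_{s-1,s+1}^2+C\norm{\mathcal F}_{s,s-1}^2.
\]
Take $\cE_s=\cE^a+\kappa\cE^b+\norm W_{L^2}^2$ with $\kappa$ small, and then take $\eta_0$ small. The interpolation inequality $\norm W_{s-1,s}\le\kappa'\norm W_{s,s+1}+C_{\kappa'}\norm W_{L^2}$, with $\kappa'$ small, finishes the proof.
\end{proof}

\begin{Lem}\label{Lem-sharp}
There are at most finitely many transverse eigenvalues with $\re\sigma\ge0$, and their eigenfunctions are smooth and decay exponentially. On $H^1_\sharp=\{W\in H^1(\Omega):W^\flat=0\}$ we have $\norm{e^{tL}}\lesssim e^{-ct}$ if \eqref{S} holds. Otherwise $\norm{e^{tL}}\lesssim(1+t)^Ce^{\omega t}$ there, where $\omega$ is the largest real part of a transverse eigenvalue.
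\end{Lem}

\begin{proof}
Let $W=e^{tL}W_0$ with $W_0\in H^1_\sharp$, and repeat the preceding proof with $s=1$, $\bv=0$, $\mathcal F=0$. The undifferentiated density always comes with a derivative of the profile, so
\[
\frac d{dt}(\cE^a+\kappa\cE^b)+c\norm{\nabla W}_{0,1}^2\lesssim\norm\zeta_{H^1}^2+\int|\ub'||\phi|^2.
\]
Add a large multiple of the basic energy inequality
\[
\frac d{dt}\int\big(\hh'(\rb)|\phi|^2+\rb|\zeta|^2\big)+2\mu\norm{\nabla\zeta}_{L^2}^2\lesssim\int|\ub'||W|^2.
\]
The Poincar\'e inequality on $\Torus^2$ and Gronwall's lemma give
\[
\norm{e^{tL}W_0}_{H^1}\le Ce^{-ct}\norm{W_0}_{H^1}+C\norm{|\ub'|^{1/2}W}_{L^2((0,t)\times\Omega)}.
\]
For fixed $t$, the map $W_0\mapsto W$ is bounded into $H^1((0,t)\times\Omega)$. By Rellich's theorem and \eqref{profile2}, $W_0\mapsto|\ub'|^{1/2}W$ is compact into $L^2$. Thus, for some $t$, the operator $e^{tL}$ has norm at most $1/2$ on a closed subspace of finite codimension, and so it lies within distance $1/2$ of a finite-rank operator.

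The semigroup is therefore quasi-compact. By \cite[Theorem V.3.7]{EN}, the spectrum of its generator in $\{\re\sigma\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace. Fourier expansion in $x_\perp$ shows that these are the transverse eigenvalues.

Finally, since $\ub>0$, \eqref{eig} is a regular ODE system for $\hat W$. Its limits at $\pm\infty$ are hyperbolic, because a constant state has no mode $e^{\sigma t+i\xi\cdot x}$ with $\xi\ne0$ and $\re\sigma\ge0$. This gives smoothness and exponential decay.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-S}]
Put $r=\phi/\rb$. The first equation of \eqref{eig} becomes
\[
\sigma r+\ub\p_1r+\dv\zeta-\frac{\ub'}{\ub}\zeta_1=0,
\]
and $p'(\rb)\phi=Kr$. Let $\varpi=\ub^{\gamma+1}$, so that $-\frac12(\varpi K\ub)'=\varpi K|\ub'|$. Take the real part of the $L^2$ inner product of the two equations with $\varpi Kr$ and $\varpi\zeta$. Dropping the nonnegative term $-\frac12\int\mb\varpi'|\zeta|^2$, we get
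\begin{multline*}
\re\sigma\int\varpi(K|r|^2+\rb|\zeta|^2)+\int\varpi|\ub'|\Big(K|r|^2+\Big(\frac{(\gamma+2)K}{\ub}-\mb\Big)\re(r\overline{\zeta_1})-\rb|\zeta_1|^2\Big)\\
+\int\varpi\big(\mu|\nabla\zeta|^2+(\mu+\lambda)|\dv\zeta|^2\big)+\re\int\varpi'\big(\mu\,\overline\zeta\cdot\p_1\zeta+(\mu+\lambda)\overline{\zeta_1}\dv\zeta\big)\le0.
\end{multline*}
Complete the squares in $r$, $\p_1\zeta$ and $\dv\zeta$, and use $\nu|\ub'|=g(\ub)$. If $\re\sigma\ge0$, this leaves
\[
(\mu|k|^2-C_*/\nu)\int\varpi|\zeta|^2\le0.
\]
Since $|k|\ge2\pi$, we get $\zeta=0$, and then the transverse momentum equations give $r=0$. The last assertion holds because $g$ is smooth and vanishes at $u_\pm$.
\end{proof}

\subsection{The zero mode}

In this subsection $x=x_1$. For planar perturbations $Y=(\phi,\psi)$ of $(\rho,m_1)$, the linearized system is
\begin{equation}\label{lin1}
\p_tY+\p_x\cA Y=0,\qquad \cA Y=\big(\psi,\ (p'(\rb)-\ub^2)\phi+2\ub\psi-\nu\p_x\zeta\big),\qquad \zeta=\frac{\psi-\ub\phi}{\rb}.
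\end{equation}
Let $\cT(t)$ be its semigroup on $H^1(\R)$. The translation mode $\bar Y=(\rb',0)$ satisfies $\cA\bar Y=0$. Fix $\ell_0\in C_c^\infty(\R)$ with $\int\ell_0\rb'=1$, and put
\[
\ell(Y)=\int\ell_0\phi\,dx,\qquad \Pi Y=Y-\ell(Y)\bar Y.
\]
The equation $\cA Y=(f_1,f_2)$ is equivalent to $\psi=f_1$ and
\[
\nu\zeta'-(\mb-K/\ub)\zeta=f_3:=(\ub+p'(\rb)/\ub)f_1-f_2.
\]
By \eqref{profile2}, the kernel of $\cA$ is spanned by $\bar Y$, and one solution is $\zeta(x)=\nu^{-1}\int_0^x\frac{\ub'(x)}{\ub'(y)}f_3(y)\,dy$. By \eqref{RH} and \eqref{profile2}, $|\ub'(x)/\ub'(y)|\lesssim e^{-c|x-y|}$ for $y$ between $0$ and $x$. Composing this right inverse with $\Pi$, we obtain an operator $\cR$, bounded on $L^2$, $L^\infty$ and $H^1$, such that
\begin{equation}\label{RA}
\cR\cA=\Pi\quad\text{on }H^1(\R).
\end{equation}
The anti-derivative system $\p_tZ+\cA\p_xZ=0$ has the semigroup
\[
S(t)Z_0=Z_0-\int_0^t\cA\cT(\tau)Z_0'\,d\tau
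\]
on $H^2(\R)$. Directly from this formula,
\begin{equation}\label{inter}
\p_xS(t)Z_0=\cT(t)Z_0'\quad(Z_0\in H^2),\qquad S(t)\cA f=\cA\cT(t)f\quad(f\in H^3).
\end{equation}

The next lemma uses the effective velocity of \cite{VY,HH}, written in Eulerian coordinates.

\begin{Lem}\label{Lem-anti}
For a shock of any strength, $Z(t)=S(t)Z_0$ satisfies
\[
\sup_{t\ge0}\norm Z_{H^2}^2+\int_0^\infty\norm{\p_xZ}_{H^1}^2dt\lesssim\norm{Z_0}_{H^2}^2.
\]
\end{Lem}

\begin{proof}
Write $Z=(\Phi,\Psi)$, $\p_xZ=(\phi,\psi)$ and $D=\p_t+\ub\p_x$, and set
\[
\xi=-\Phi/\rb,\qquad \Upsilon=\Psi-\ub\Phi,\qquad H=\Upsilon-\nu\xi_x.
\]
Then $D\xi=\zeta+\ub'\xi=\Upsilon_x/\rb$ and $D\Upsilon=-p'(\rb)\phi+\nu\zeta_x+\mb\ub'\xi$. Insert $\phi=-(\rb\xi)_x$ and $\zeta_x=D\xi_x-\ub''\xi$. The coefficient of $\xi$ vanishes by \eqref{profile}, and we find
\begin{equation}\label{eff}
\rb D\xi=H_x+\nu\xi_{xx},\qquad DH=K\xi_x.
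\end{equation}
Multiply these equations by $\varpi\xi$ and $\varpi H/K$, where $\varpi=1+\kappa\ub$. Since $\ub/K$ is a positive multiple of $\ub^{\gamma+1}$,
\[
\frac12\frac d{dt}\int\varpi\Big(\rb\xi^2+\frac{H^2}K\Big)+\int\Big(\frac{\kappa\mb}2|\ub'|\xi^2+c|\ub'|H^2+\nu\xi_x^2\Big)\le\kappa\int|\ub'||\xi||H+\nu\xi_x|,
\]
with $c$ independent of $\kappa$. For small $\kappa>0$ the right side is absorbed.

Next, write \eqref{eff} as $\rb D\xi=\Upsilon_x$ and $D\Upsilon=(K-\nu\ub')\xi_x+\nu(\Upsilon_x/\rb)_x$. Multiplying by $\xi$ and $\Upsilon/K$ gives
\[
\frac d{dt}\int\Big(\rb\xi^2+\frac{\Upsilon^2}K\Big)+c\int\Upsilon_x^2\lesssim\int\big(|\ub'|\Upsilon^2+\xi_x^2\big)\lesssim\int\big(|\ub'|H^2+\xi_x^2\big).
\]
As $|Z_x|\lesssim|\xi_x|+|\Upsilon_x|+|\ub'||\xi|$, we conclude that $\sup_t\norm Z_{L^2}^2+\int_0^\infty\norm{Z_x}_{L^2}^2dt\lesssim\norm{Z_0}_{H^1}^2$. Lemma \ref{Lem-damp} with $s=1$, applied to $(\phi,\zeta\ev_1)$, supplies the remaining derivatives.
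\end{proof}

\begin{Lem}\label{Lem-decay}
For a shock of any strength, $Z\in H^2(\R)$ and $f\in H^1(\R)$,
\begin{align}
\langle\Pi\cT(t)Z'\rangle_t&\lesssim(1+t)^{-1/4}\norm Z_{H^2},\label{dec1}\\
\langle\Pi\cT(t)f\rangle_t&\lesssim\norm f_*+(1+t)^{-1/4}\norm f_{H^1}.\label{dec2}
\end{align}
If moreover $f=f_0+f_1'$ with $f_0\in L^1$ and $f_1\in L^2$, then
\begin{equation}\label{dec3}
\limsup_{t\to\infty}\langle\Pi\cT(t)f\rangle_t\lesssim\Big|\int f_0\,dx\Big|.
\end{equation}
\end{Lem}

\begin{proof}
We gain decay from differences in time; compare the use of time derivatives in \cite{HX}. Let $\Delta_h=S(h)-I$ for $0\le h\le1$, and $d(t)=\norm{\p_xS(t)Z}_{H^1}$. By the definition of $S$,
\[
\norm{\Delta_hS(t)Z}_{H^2}\lesssim d(t)+d(t+h)+\int_t^{t+1}d(\tau)\,d\tau.
\]
So Lemma \ref{Lem-anti} gives $\int_0^\infty\norm{\Delta_hS(\tau)Z}_{H^2}^2d\tau\lesssim\norm Z_{H^2}^2$. Since $S$ is bounded and $\Delta_hS(t)=S(t-\tau)\Delta_hS(\tau)$, averaging over $\tau\in(0,t)$ yields
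\begin{equation}\label{diff}
\norm{\Delta_hS(t)Z}_{H^2}\lesssim(1+t)^{-1/2}\norm Z_{H^2}.
\end{equation}
Next, $\cA\int_0^1\p_xS(h)Z\,dh=-\Delta_1Z$. By \eqref{RA}, therefore,
\begin{equation}\label{ident}
\Pi Z'=-\cR\Delta_1Z-\int_0^1\Pi\p_x\Delta_hZ\,dh.
\end{equation}
Applied to $S(t)Z$, this identity and \eqref{diff} give
\begin{equation}\label{dec0}
\norm{\Pi\cT(t)Z'}_{H^1}\lesssim(1+t)^{-1/2}\norm Z_{H^2}.
\end{equation}

We claim that for $R\ge1$,
\begin{equation}\label{agmon}
\norm Z_{W^{1,\infty}}\lesssim R^{-1/2}\norm Z_{L^2}+R^{1/2}\norm{\Pi Z'}_{H^1}.
\end{equation}
Indeed, integrate $Z'=\ell(Z')\bar Y+\Pi Z'$ over $(-y,y)$ and average over $y\in(R,2R)$. This bounds $|\ell(Z')|$, and hence $\norm{Z'}_{L^\infty}$, by the right side of \eqref{agmon}. Comparing $Z(x)$ with its mean over $(x,x+R)$ then bounds $\norm Z_{L^\infty}$.

Apply \eqref{agmon} to $S(t)Z$ with $R=(1+t)^{1/2}$. We obtain
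\begin{equation}\label{Sinf}
\norm{S(t)Z}_{W^{1,\infty}}\lesssim(1+t)^{-1/4}\norm Z_{H^2}.
\end{equation}
Hence $\Delta_hS(t)=S(t/2)\Delta_hS(t/2)$ has norm $O((1+t)^{-3/4})$ from $H^2$ to $W^{1,\infty}$. Using \eqref{ident} in $L^\infty$, together with \eqref{dec0}, we get \eqref{dec1}.

For $f\in H^3$, \eqref{RA} and \eqref{inter} give $\Pi\cT(t)f=\cR S(t)\cA f$. Thus $\langle\Pi\cT(t)f\rangle_t\lesssim(1+t)^{1/4}\norm f_{H^3}$ by Lemma \ref{Lem-anti} and \eqref{Sinf}. For general $f$ and $0<\varrho\le1$, write $f=f^\varrho+Z'$, where $f^\varrho$ is the part with frequencies $|\xi|\le\varrho$. A dyadic summation shows that
\[
\norm{f^\varrho}_{H^3}\lesssim\varrho^{1/2}\norm f_*,\qquad \norm Z_{H^2}\lesssim\varrho^{-1/2}\norm f_*+\norm f_{H^1}.
\]
The choice $\varrho=(1+t)^{-1/2}$ proves \eqref{dec2}. If instead $\varrho$ is fixed, \eqref{dec1} and \eqref{dec2} bound the left side of \eqref{dec3} by $C\norm{f^\varrho}_*$. As $\varrho\to0$, this tends to a constant times $|\int f_0|$.
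\end{proof}

\section{Reformulated problem}\label{S4}

Assume the hypotheses of Theorem \ref{Thm-stab}. Then $|M|\lesssim\e$, and
\begin{equation}\label{B}
\norm\cB_{W^{4,\infty}}\lesssim\e(1+t)^{-1/2},\qquad \norm{\cB-\Theta}_{W^{4,\infty}}\lesssim\e e^{-ct}.
\end{equation}
The local theory gives a unique solution with $U-\Ub-\cB\in C_tH^3$ and with velocity perturbation in $L^2_tH^4$. It continues as long as the $H^3$ norm stays bounded and $\rho$ stays away from zero. We pass to the frame that moves with the shift, and define
\begin{equation}\label{shift}
\begin{gathered}
\Ut(x,t)=\Ub(x_1)+\cB(x+X(t)\ev_1,t),\qquad V(x,t)=U(x+X(t)\ev_1,t)-\Ut(x,t),\\
Y=V^\parallel,\qquad \dot X=-\ell(Y),\qquad X(0)=0.
\end{gathered}
\end{equation}
The equation for $X$ is an ODE with a Lipschitz right side. From now on $(\rho,\uv)$ denotes the solution in the moving frame. We have
\begin{equation}\label{V}
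\p_tV+\sum_i\p_i\big(F_i[\Ut+V]-F_i[\Ut]\big)=\dot X(\Ub'+\p_1V)+E,
\end{equation}
where $E=-(\p_t\cB)(x+X\ev_1,t)-\sum_i\p_iF_i[\Ut]$. The following lemma is proved in the appendix.

\begin{Lem}\label{Lem-E}
As long as $|\dot X|\le a_2/2$, we have $E=E_d+E_p$, where $E_d$ is independent of $x_\perp$, its last two components vanish, and
\[
\norm{E_d}_{L^1}+\norm{E_d}_{3,2}\lesssim\e(1+t)^{-3/2},\qquad \norm{E_p}_{L^1}+\norm{E_p}_{3,2}\lesssim\e e^{-ct}.
\]
If $|\dot X|\le a_2/2$ for all time, then
\begin{equation}\label{mass}
\int_\R Y(x_1,0)\,dx_1+\int_0^\infty\!\!\int_\R E^\parallel\,dx_1dt=-X_\infty(\jump\rho,0).
\end{equation}
\end{Lem}

Averaging \eqref{V} over $\Torus^2$ gives
\begin{equation}\label{Y}
\p_tY+\p_1(\cA Y+G)=\dot X\bar Y+E^\parallel,\qquad G:=\big(F_1[\Ut+V]-F_1[\Ut]\big)^\parallel-\cA Y-\dot XY.
\end{equation}
Let $(\rt,\uvt)$ be the density and velocity of $\Ut$, and let $W=(\phi,\zeta)=(\rho-\rt,\uv-\uvt)$. Then
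\begin{equation}\label{W}
\p_tW=LW-(\bv\cdot\nabla\phi,0)+\cN+\cS,\qquad \bv=\uv-\uvb-\dot X\ev_1.
\end{equation}
Here $\cS=(\tilde E_0,(\tilde{\mathbf E}-\tilde E_0\uvt)/\rt)$ with $(\tilde E_0,\tilde{\mathbf E})=\dot X\Ub'+E$, and $\cN=(\cN_0,\mathbf N)$ with
\begin{equation}\label{N}
\begin{aligned}
\cN_0&=-(\rho-\rb)\dv\zeta-\zeta\cdot\nabla(\rt-\rb)-\phi\dv(\uvt-\uvb),\\
\mathbf N&=-\bv\cdot\nabla\zeta-\zeta\cdot\nabla(\uvt-\uvb)-\nabla\big(\hh(\rho)-\hh(\rt)-\hh'(\rb)\phi\big)
+\Big(\frac1\rho-\frac1{\rb}\Big)\Lame\zeta-\phi\Big(\frac{\Lame\uvt}{\rho\rt}-\frac{\Lame\uvb}{\rb^2}\Big).
\end{aligned}
\end{equation}

\begin{Prop}[A priori estimates]\label{Prop-apriori}
There are $\eta>0$ and $C>0$, independent of $T$, such that if $\e\le\eta$ and
\begin{equation}\label{boot}
\sup_{t\le T}\big(\norm{W(t)}_{H^3}+\langle Y(t)\rangle_t\big)\le\eta,
\end{equation}
then the left side of \eqref{boot} is at most $C\e$.
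\end{Prop}

\section{A priori estimates}\label{S5}

Throughout this section $\e\le\eta$, \eqref{boot} holds with $\eta$ small, and $t\le T$. Then $|\dot X|\lesssim\eta(1+t)^{-1/2}$, so Lemmas \ref{Lem-damp} and \ref{Lem-E} apply. Let $\mathsf P=\operatorname{diag}(1,1,0,0)$ and $\zeta_\perp=(\zeta_2,\zeta_3)$. Since $V=(\phi,\rho\zeta+\phi\uvt)$, the $L^2$ norms of $\mathsf PV$ and $\mathsf PW$ are equivalent, and so are their $H^3$ norms. We use repeatedly that $H^2(\Omega)$ and $H^3(\Omega)$ are algebras and that $H^2\cdot H^1\subset H^1$.

\begin{Lem}\label{Lem-1}
For some $c>0$,
\[
e^{2ct}\norm{\nabla_\perp W(t)}_{H^2}^2+\int_0^te^{2c\tau}\norm{\nabla_\perp W}_{2,3}^2d\tau\lesssim\e^2.
\]
In particular, $\norm{V^\sharp(t)}_{H^2}\lesssim\e e^{-ct}$.
\end{Lem}

\begin{proof}
For $i=2,3$, the function $\p_iW$ solves \eqref{damp-eq} with $\mathcal F=\p_i(\cN+\cS)-(\p_i\bv\cdot\nabla\phi,0)$. In each term of $\mathcal F$, the derivative $\p_i$ falls on $W$, on $P_\pm$ or on $E_p$. Hence
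\[
\norm{\mathcal F}_{2,1}+\norm{(\p_t-L)\p_iW}_{H^1}\lesssim\eta\norm{\p_iW}_{2,3}+\e e^{-c't}
\]
for some $c'>0$. Let $c$ be small compared with $c'$ and with the rates in Lemmas \ref{Lem-damp} and \ref{Lem-sharp}, and put $I=\int_0^te^{2c\tau}\norm{\p_iW}_{2,3}^2d\tau$. Since $(\p_iW)^\flat=0$, Duhamel's formula, Lemma \ref{Lem-sharp} and Young's inequality give
\[
\int_0^te^{2c\tau}\norm{\p_iW}_{L^2}^2d\tau\lesssim\e^2+\eta^2I.
\]
Lemma \ref{Lem-damp} with $s=2$ then gives $e^{2ct}\norm{\p_iW}_{H^2}^2+I\lesssim\e^2+\eta^2I$, and the last term is absorbed. The bound on $V^\sharp$ follows from \eqref{B} and the Poincar\'e inequality.
\end{proof}

\begin{Lem}\label{Lem-2}
We have
\begin{gather}
\norm{\mathsf PW(t)}_{H^3}^2\lesssim\e^2(1+t)^{-3}+\int_0^te^{-c(t-\tau)}\norm Y_{L^2}^2d\tau,\label{slave}\\
\norm{\zeta_\perp(t)}_{L^2}^2+\int_0^t\norm{\nabla\zeta_\perp}_{L^2}^2d\tau\lesssim\e^2,\qquad
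\norm{W(t)}_{H^3}\lesssim\e+\sup_{\tau\le t}\norm Y_{L^2}.\label{shear}
\end{gather}
\end{Lem}

\begin{proof}
The function $\mathsf PW$ solves \eqref{damp-eq} with $\mathcal F=[\mathsf P,L]W+\mathsf P(\cN+\cS)$. Every term of $[\mathsf P,L]W$ contains a transverse derivative of $W$. Every term of $\mathsf P\cN$ that involves $\zeta_\perp$ contains a transverse derivative of $W$ or of $\Ut$. Therefore
\[
\norm{\mathcal F}_{3,2}\lesssim\eta\norm{\mathsf PW}_{3,4}+\norm{\nabla_\perp W}_{2,3}+|\dot X|+\e(1+t)^{-3/2}.
\]
Also $|\dot X|+\norm{\mathsf PW}_{L^2}\lesssim\norm Y_{L^2}+\e e^{-ct}$. Thus \eqref{slave} follows from Lemma \ref{Lem-damp} with $s=3$ and Lemma \ref{Lem-1}.

By Lemmas \ref{Lem-E} and \ref{Lem-1} and \eqref{B}, the last two equations of \eqref{W} imply
\[
\big\lVert\rho\big(\p_t+(\uv-\dot X\ev_1)\cdot\nabla\big)\zeta_\perp-\mu\Delta\zeta_\perp\big\rVert_{L^2}\lesssim\e e^{-ct}.
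\]
Multiply by $\zeta_\perp$ and use $\p_t\rho+\dv(\rho(\uv-\dot X\ev_1))=0$. This gives the first bound in \eqref{shear}. The second follows from Lemma \ref{Lem-damp} applied to \eqref{W}, because $\norm\cN_{3,2}\lesssim\eta\norm W_{3,4}$ and $\norm\cS_{3,2}\lesssim|\dot X|+\e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-apriori}]
Note that $F_1[U]^\parallel=(m_1,\ \mathsf p(U)-\nu\p_1(m_1/\rho))^\flat$ involves only $(\rho,m_1)$. Taylor's formula and Moser's inequalities give
\begin{equation}\label{G}
\norm G_{H^2}\lesssim\big(\norm{\mathsf PV}_{L^\infty}+\norm\cB_{W^{3,\infty}}+|\dot X|\big)\norm{\mathsf PV}_{H^3}\lesssim\eta(1+t)^{-1/2}\norm{\mathsf PW}_{H^3}.
\end{equation}
Put $n(t)=\langle Y(t)\rangle_t$ and $n_G(t)=(1+t)^{3/4}\norm{G(t)}_{H^2}$. By \eqref{slave} and \eqref{G}, $\sup n_G\lesssim\eta(\e+\sup n)$.

Since $\Pi\cT(t)\bar Y=0$, Duhamel's formula for \eqref{Y} reads
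\begin{equation}\label{duh}
\begin{gathered}
\Pi Y(t)=Y_{\rm lin}(t)-\int_0^t\Pi\cT(t-\tau)\p_1G(\tau)\,d\tau,\\
Y_{\rm lin}(t):=\Pi\cT(t)Y(0)+\int_0^t\Pi\cT(t-\tau)E^\parallel(\tau)\,d\tau.
\end{gathered}
\end{equation}
By \eqref{dec2} and Lemma \ref{Lem-E}, $\langle Y_{\rm lin}(t)\rangle_t\lesssim\e$. By \eqref{dec1},
\begin{equation}\label{nl}
\langle\Pi Y(t)-Y_{\rm lin}(t)\rangle_t\lesssim\int_0^t\Big(\frac{(1+t)^{1/4}}{(1+t-\tau)^{1/2}}+\frac{(1+t)^{1/2}}{(1+t-\tau)^{3/4}}\Big)\frac{n_G(\tau)}{(1+\tau)^{3/4}}\,d\tau\lesssim\sup n_G.
\end{equation}
It remains to control $\ell(Y)$. The first component of $\cA Y$ is the second component of $\Pi Y$. So \eqref{shift} and \eqref{Y} give
\begin{equation}\label{ell}
\Big|\frac d{dt}\ell(Y)+\ell(Y)\Big|\lesssim\norm{\Pi Y}_{L^\infty}+\norm G_{L^2}+\e(1+t)^{-3/2}.
\end{equation}
Altogether, $\sup n\lesssim\e+\sup n_G\lesssim\e+\eta\sup n$. Hence $\sup n\lesssim\e$, and \eqref{shear} completes the proof.
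\end{proof}

\section{Time-asymptotic stability}\label{S6}

For small $\e$, Proposition \ref{Prop-apriori} and continuation give a global solution, and the estimates of Section \ref{S5} hold for all $t$. We first improve the decay of $Y$ slightly, and then find the limit of $X$.

\begin{Lem}\label{Lem-o}
As $t\to\infty$, $n(t)\to0$ and $n_G(t)\to0$.
\end{Lem}

\begin{proof}
Fix $T\ge1$ and let
\[
f=\cT(T)Y(0)+\int_0^T\cT(T-\tau)E^\parallel d\tau+X_\infty\bar Y,\qquad f_0=Y(0)+\int_0^TE^\parallel d\tau+X_\infty\bar Y.
\]
Because \eqref{lin1} is in divergence form, $f-f_0$ is the derivative of an $L^2$ function. By Lemma \ref{Lem-E}, $f_0\in L^1$ and $|\int f_0|\lesssim T^{-1/2}$. For $t>T$,
\[
Y_{\rm lin}(t)=\Pi\cT(t-T)f+\int_T^t\Pi\cT(t-\tau)E^\parallel d\tau.
\]
Apply \eqref{dec3} to the first term and \eqref{dec2} to the second. We get $\limsup_t\langle Y_{\rm lin}(t)\rangle_t\lesssim T^{-1/2}$. As $T$ is arbitrary, $\langle Y_{\rm lin}(t)\rangle_t\to0$.

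A bounded interval of $\tau$ contributes $o(1)$ to the integral in \eqref{nl}. Hence \eqref{nl} and \eqref{ell} give $\limsup n\lesssim\limsup n_G$. On the other hand, \eqref{slave} and \eqref{G} give $\limsup n_G\lesssim\eta\limsup n$. Both quantities are finite and $\eta$ is small, so both vanish.
\end{proof}

\begin{Lem}\label{Lem-X}
$X(t)\to X_\infty$ as $t\to\infty$.
\end{Lem}

\begin{proof}
Write $x=x_1$ and $\cA Y=A(x)Y-\p_x(B(x)Y)$. Here $B$ is bounded, and $A\to A_\pm$ exponentially as $x\to\pm\infty$. The row vector $l=(a_2,-1)$ satisfies $lA_+=a_1l$. Decompose it as $l=l_1^-+l_2^-$ with $l_i^-A_-=a_i^-l_i^-$, where $a_{1,2}^-=u_-\mp c_->0$. Let $\varkappa$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Given $t$, put $R=\sqrt t$ and define, for $0\le\tau\le t$,
\[
\varphi(x,\tau)=\begin{cases}
\varkappa\big((x+a_1(t-\tau))/R\big)\,l,&x\ge0,\\[2pt]
\sum_{i=1}^2\varkappa\big((-x-a_i^-(t-\tau))/R\big)\,l_i^-,&x\le0.
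\end{cases}
\]
Then $\varphi=l$ for $|x|\le R$, and $\p_\tau\varphi+\p_x\varphi A_\pm=0$ for $\pm x>0$. Moreover,
\[
\norm{\varphi(t)}_{L^2}\lesssim R^{1/2},\qquad \norm{\p_x\varphi}_{L^2}\lesssim R^{-1/2},\qquad \norm{\p_x^2\varphi}_{L^2}\lesssim R^{-3/2}.
\]
Test \eqref{Y} with $\varphi$. Since $\int\varphi\bar Ydx=a_2\jump\rho+O(e^{-cR})$, we find
\begin{multline*}
\Big|a_2\jump\rho X(t)+\int\varphi(0)Y(0)\,dx+\int_0^t\!\!\int\varphi E^\parallel dx\,d\tau\Big|\\
\lesssim R^{1/2}\norm{Y(t)}_{L^2}+\int_0^t\big(R^{-3/2}\norm Y_{L^2}+R^{-1/2}\norm G_{L^2}\big)d\tau+te^{-cR}.
\end{multline*}
By Lemma \ref{Lem-o}, $\norm{Y(\tau)}_{L^2}=o(\tau^{-1/4})$ and $\norm{G(\tau)}_{L^2}=o(\tau^{-3/4})$. So the right side tends to zero. The functions $\varphi$ are uniformly bounded and tend to $l$ pointwise as $t\to\infty$. By dominated convergence and \eqref{mass}, the sum of the two integrals on the left tends to $-a_2\jump\rho X_\infty$.
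\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-stab}]
The uniform bound, the decay of the non-zero modes and \eqref{rate} follow from Proposition \ref{Prop-apriori}, Lemma \ref{Lem-1} and \eqref{B}. Since $\norm\vartheta_{L^\infty}\lesssim(1+t)^{-1}$, Lemma \ref{Lem-o} gives \eqref{sharp}.

By \eqref{slave}, $\norm{\mathsf PW}_{H^3}\to0$. The function $\norm{\nabla\zeta_\perp}_{L^2}^2$ is integrable in time by \eqref{shear}, and it is Lipschitz because $\p_t\zeta$ is bounded in $H^1$. So it tends to zero, and $\norm{\nabla\zeta_\perp}_{L^\infty}\to0$ by interpolation with the $H^3$ bound. As $\zeta_\perp$ is bounded in $L^2(\Omega)$, this forces $\norm{\zeta_\perp}_{L^\infty}\to0$. Together with \eqref{B} and Lemma \ref{Lem-X}, this proves \eqref{conv}.
\end{proof}

\section{Instability of strong shocks}\label{S7}

\subsection{The rescaled eigenvalue problem}

As in \cite{HLaZ,HLyZ}, we rescale so that the profile has a limit at infinite strength. Measure length, time, density, velocity and pressure in units of $\nu/\mb$, $\nu/(\mb u_-)$, $\rho_-$, $u_-$ and $\mb u_-$. Then $\mb=\nu=u_-=1$ and $u_+=\delta:=\rho_-/\rho_+$. Until the end of Subsection \ref{S73}, we write $\mu$ for the rescaled viscosity $\mu/\nu$, $u$ for $\ub$, and $x$ for $x_1$. The admissible wave numbers in $x_2$ are the multiples of $2\pi\nu/\mb$. If $\mb\ge2\pi\nu$, one of them lies in $[6,7]$. It therefore suffices to find a positive eigenvalue for every $k\in[6,7]$ when $\delta$ is small.

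With $p_+=(1-\delta)/(1-\delta^\gamma)\le1$, the profile satisfies
\[
-u'=g(u)=1-u-p_+\delta^\gamma(u^{-\gamma}-1),\qquad K=\gamma p_+(\delta/u)^\gamma.
\]
Translate it so that $u(0)=2\delta$. For small $\delta$ we have $g(2\delta)\ge1/3$. By concavity, $(1-u)/3\le g\le1-u$ on $[2\delta,1]$, and $g\ge(u-\delta)/(3\delta)$ on $[\delta,2\delta]$. Hence, uniformly in $\delta$,
\begin{equation}\label{layers}
1-u\le e^{x/3}\ \ (x\le0),\qquad u\sim\delta+|x|\ \ (-1\le x\le0),\qquad u-\delta\le\delta e^{-x/(3\delta)}\ \ (x\ge0).
\end{equation}
Since $|u'-u+1|\le\delta/u$, it follows that $u\to u_0:=1-e^x$ uniformly on $(-\infty,0]$ as $\delta\to0$.

Seek a solution of \eqref{eig} of the form $(\phi,\zeta)=(r,w,iv,0)(x)e^{ikx_2}$. With $j=ur+w/u$ and $d=w'-kv$, the system becomes
\begin{equation}\label{eig2}
\begin{aligned}
&\sigma r+j'=kv/u,\\
&\sigma w/u+w'+u'j+(Kur)'=\mu(w''-k^2w)+(1-\mu)d',\\
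&\sigma v/u+v'+kKur=\mu(v''-k^2v)+(1-\mu)kd.
\end{aligned}
\end{equation}
Introduce the flux variables (compare \cite{HLyZ})
\[
q=uj,\qquad N=q+w+Kur-w'+(1-\mu)kv,\qquad T=v-\mu v'+\mu kw.
\]
Then $ur=(q-w)/u$, and \eqref{eig2} is equivalent to the following system $\yv'=\mathbb A_\delta(x)\yv$ for $\yv=(q,w,N,T,v)$:
\begin{equation}\label{ode}
\begin{aligned}
q'&=\frac{u'}uq-\frac\sigma u(q-w)+kv,\\
w'&=\frac Ku(q-w)+q+w-N+(1-\mu)kv,\\
N'&=-\frac\sigma uq-\mu k^2w+kv,\\
T'&=k(q+w-N)-\Big(\frac\sigma u+\mu k^2\Big)v,\\
\mu v'&=\mu kw-T+v.
\end{aligned}
\end{equation}
We take
\[
\sigma=\sqrt\delta\,\Lambda,\qquad \Lambda\in[\Lambda_1,\Lambda_2]\subset(0,\infty).
\]
The terms $u'q/u$ and $K(q-w)/u$ cannot increase the maximum norm $|\yv|$ on $\R^5$. So the upper right derivative of $|\yv|$ satisfies
\begin{equation}\label{max}
D^+|\yv|\le C(1+\sigma/u)|\yv|,
\end{equation}
where $C$ depends only on $\mu$.

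\subsection{The pressureless layer}

Let $\mathbb A_0(x)$, $x<0$, be the matrix of \eqref{ode} with $u=u_0$ and $K=\sigma=0$. At a constant state $(u,K)$, the exponents $z$ of the solutions $e^{zx}$ of \eqref{ode} are the roots of the product of the acoustic and shear dispersion relations,
\begin{equation}\label{char}
\Big[(K+\sigma+uz)(z^2-k^2)-\frac{(\sigma+uz)^2}u\Big]\Big[\mu(z^2-k^2)-z-\frac\sigma u\Big]=0.
\end{equation}
For $\mu<1$, the matrix $\mathbb A_0(-\infty)$ thus has three nonpositive eigenvalues and the two positive ones
\[
\alpha=\frac12+\sqrt{k^2+\frac14}\ <\ \beta=\frac1{2\mu}+\sqrt{k^2+\frac1{4\mu^2}}.
\]
Let $\cU_0$ be the space of real solutions of $\yv'=\mathbb A_0\yv$ that are $O(e^x)$ at $-\infty$. It has dimension two, and its elements are $O(e^{\alpha x})$. By \eqref{max} they are bounded on $[-1,0)$. Hence $(w,N,T,v)$ is Lipschitz up to $x=0$.

\begin{Lem}\label{Lem-layer}
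There is an absolute constant $\kappa_0\in(0,1/2)$ such that, for $0<\mu\le\kappa_0$ and $k\in[6,7]$, the map $\yv\mapsto(w(0),v(0))$ is an isomorphism from $\cU_0$ to $\R^2$. The solution with $(w(0),v(0))=(1,0)$ satisfies $N(0)>T(0)$.
\end{Lem}

\begin{proof}
All constants in this proof are absolute.

\emph{Step 1: an integral equation.} Let $\yv\in\cU_0$ satisfy $v(0)=0$. Differentiate the second equation of \eqref{eig2} and subtract $k$ times the third. With $K=\sigma=0$, we obtain
\begin{equation}\label{red}
j=k\int_{-\infty}^x\frac v{u_0},\qquad d''-d'-k^2d=-(e^xj)',\qquad v'-\mu v''+\mu k^2v=(1-\mu)kd.
\end{equation}
Also, \eqref{ode} gives $T'=kd$. Hence, with integrals over $(-\infty,0)$,
\begin{equation}\label{traces}
w(0)=\int(d+kv),\qquad T(0)=k\int d,\qquad N(0)=k\int v-\mu k^2\int w.
\end{equation}
By the first two equations of \eqref{red}, $d=ae^{\alpha x}+\cV v$ for some constant $a$, where
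\[
\cV v(x)=-\int_{-\infty}^x\frac{\alpha e^{\alpha(x-y)}+(\alpha-1)e^{(1-\alpha)(x-y)}}{2\alpha-1}\,e^yj(y)\,dy.
\]
Put $|f|_x=\int_{-\infty}^xe^{(1-\alpha)y}|f(y)|\,dy$, and let $\mathcal X$ be the weighted $L^1$ space with norm $|\cdot|_0$. As $\alpha\ge2$, we have $\int_s^0e^{(1-\alpha)y}dy\le e^{(1-\alpha)s}u_0(s)$. Fubini's theorem then gives
\begin{equation}\label{volt}
|\cV v(x)|\le ke^{\alpha x}|v|_x,\qquad |\cV v|_x\le k\int_{-\infty}^xe^y|v|_y\,dy.
\end{equation}

The operator on the left of the third equation of \eqref{red} is $\mu(\p_x+b)(\beta-\p_x)$, where $b=k^2/\beta=O(\mu)$ and $\mu\beta=1+\mu b$. Let $h(x)=\int_{-\infty}^xe^{-b(x-y)}d(y)\,dy$. Since $v(0)=0$,
\begin{align*}
v=\cG_\mu d&:=\frac{(1-\mu)k}\mu\int_x^0e^{\beta(x-y)}h(y)\,dy\\
&=\frac{(1-\mu)k}{\mu\beta}\Big(h(x)-e^{\beta x}h(0)+\int_x^0e^{\beta(x-y)}h'(y)\,dy\Big).
\end{align*}
We have $|h(0)|+|h|_0+|h'|_0\lesssim|d|_0$ and $h'=d-bh$. The last two terms in the bracket have norm at most $C|d|_0/(\beta+1-\alpha)$ in $\mathcal X$. Therefore
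\[
\norm{\cG_\mu-\cG_0}_{\mathcal X\to\mathcal X}\lesssim\mu,\qquad\text{where }\ \cG_0d:=k\int_{-\infty}^xd.
\]
Since $|\cG_0d|_x\le\frac k{\alpha-1}|d|_x$, iteration of \eqref{volt} gives $\norm{(\cV\cG_0)^n}\le C^n/n!$. Thus $I-\cV\cG_\mu$ is invertible on $\mathcal X$ for $\mu=0$, and hence for small $\mu$. We conclude that
\begin{equation}\label{dform}
d=a(I-\cV\cG_\mu)^{-1}e^{\alpha x}.
\end{equation}
If $a=0$, then $\yv=0$. So the elements of $\cU_0$ with $v(0)=0$ form exactly a line, and we normalize $a=1$. By \eqref{dform}, the three numbers \eqref{traces} are then within $O(\mu)$ of
\begin{equation}\label{traces0}
w_*=\frac{v_*(0)}k+k\int v_*,\qquad T_*=v_*(0),\qquad N_*=k\int v_*,
\end{equation}
where $v_*=\cG_0(I-\cV\cG_0)^{-1}e^{\alpha x}$.

\emph{Step 2: computation of $v_*$.} Consider the equation
\begin{equation}\label{hyp}
v''-v'-k^2v=e^x\big(v''-2v'+(1-k^2)v\big).
\end{equation}
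Since $\alpha^2-\alpha=k^2$, it has the solution $v=\frac k\alpha\sum_{n\ge0}v_ne^{(\alpha+n)x}$ with
\[
v_0=1,\qquad v_n=\frac{(\alpha+n-2)^2-k^2}{n(n+2\alpha-1)}\,v_{n-1}.
\]
Here $v_1=-\frac{\alpha-1}{2\alpha}$, and $v_n<0$ for all $n\ge1$ because $\alpha>k$. The series $\sum v_nz^n$ is the hypergeometric function ${}_2F_1(\alpha-1+k,\alpha-1-k;2\alpha;z)$. By Gauss's summation formula it converges at $z=1$, with sum
\[
\frac{\Gamma(2\alpha)}{\Gamma(\alpha+1-k)\,\Gamma(\alpha+1+k)}>0.
\]
So it is decreasing and positive on $[0,1]$. In particular, $v>0$ on $(-\infty,0]$ and $v'\in\mathcal X$.

Define $j$ by $-kj=v''-2v'+(1-k^2)v$. Then \eqref{hyp} reads
\begin{equation}\label{hyp2}
v''-v'-k^2v=-ke^xj,
\end{equation}
and subtracting the two relations gives $ku_0j=v'-v$. Differentiating this and using \eqref{hyp2}, we get $u_0j'=kv$. Thus $j$, $v$ and $d=v'/k$ solve \eqref{red} with $\mu=0$, and $e^{-\alpha x}d\to1$ at $-\infty$. This shows that $v=v_*$.

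\emph{Step 3: the sign.} Clearly $w_*>0$. Keeping only the terms $n=0,1$, we find
\[
\frac\alpha k(N_*-T_*)=-\sum_{n\ge0}v_n\frac{\alpha+n-k}{\alpha+n}\ge\frac{\alpha-1-(\alpha-k)(\alpha+3)}{2\alpha(\alpha+1)}.
\]
For $k\ge6$ we have $\alpha>6.5$ and $\alpha-k\le\frac12+\frac1{8k}<0.53$. The numerator therefore exceeds $0.47\alpha-2.59>0.4$. So $w_*$ and $N_*-T_*$ have positive lower bounds for $k\in[6,7]$. By Step 1, $w(0)>0$ and $N(0)>T(0)$ for small $\mu$, and the lemma follows.
\end{proof}

\subsection{Matching across the thin layer}\label{S73}

Fix $\gamma>1$ and $\mu\in(0,\kappa_0]$. Let $\yv_0^1,\yv_0^2\in\cU_0$ be the solutions with $(w(0),v(0))=(1,0)$ and $(0,1)$. They depend continuously on $k$. Define
\begin{equation}\label{disp}
\mathcal D(\Lambda)=\Lambda^2+kT_0^1(0)-\sqrt{k^2+\Lambda^2/\gamma}\;N_0^1(0).
\end{equation}
By Lemma \ref{Lem-layer}, $\mathcal D(0)<0$, while $\mathcal D(\Lambda)\to+\infty$ as $\Lambda\to\infty$. We choose $0<\Lambda_1<\Lambda_2$ so that
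\begin{equation}\label{signs}
\mathcal D(\Lambda_1)<0<\mathcal D(\Lambda_2)\qquad\text{for all }k\in[6,7].
\end{equation}
In this subsection the constants are independent of $\delta$, and all limits as $\delta\to0$ are uniform in $(k,\Lambda)\in[6,7]\times[\Lambda_1,\Lambda_2]$.

For each $h>0$, $\mathbb A_\delta\to\mathbb A_0$ uniformly on $(-\infty,-h]$. The system with matrix $\mathbb A_0-I$ has an exponential dichotomy on $(-\infty,-1]$. Such dichotomies persist, with continuous projections, under uniformly small perturbations \cite[Lecture 4]{Cop}. So, for small $\delta$, \eqref{ode} has two independent real solutions $\yv_\delta^1,\yv_\delta^2$ that are $O(e^x)$ at $-\infty$, are continuous in $\Lambda$, and converge to $\yv_0^1,\yv_0^2$ locally uniformly on $(-\infty,0)$.

\begin{Lem}\label{Lem-thin}
Let $(\yv,\yv_0)=(\yv_\delta^i,\yv_0^i)$ with $i=1$ or $2$, and let $x_\delta=\delta^{7/8}$. As $\delta\to0$,
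\[
(q,w)(x_\delta)\to0,\qquad (N,T,v)(x_\delta)\to(N_0,T_0,v_0)(0),\qquad \frac\sigma\delta\,q(x_\delta)\to\Lambda^2w_0(0).
\]
Moreover, $|\yv(x)|\lesssim e^{C(x-x_\delta)/\sqrt\delta}$ for $x\ge x_\delta$.
\end{Lem}

\begin{proof}
By \eqref{layers},
\begin{equation}\label{small}
\int_{-1}^{x_\delta}\frac\sigma u\,dx\lesssim\delta^{1/2}|\log\delta|+\delta^{3/8}\to0.
\end{equation}
So \eqref{max} shows that $\yv$ is bounded on $[-1,x_\delta]$, and it also gives the last assertion. The derivatives of $N,T,v$ are $O(1+\sigma/u)$ on $[-1,x_\delta]$, which proves their convergence.

The function $j=q/u$ satisfies
\begin{equation}\label{jeq}
j'=\frac{kv}u-\frac{\sigma(q-w)}{u^2}.
\end{equation}
Integrating from $-1$ and using \eqref{layers}, we get $|j|\lesssim1+|\log u|+\sigma/u$ on $[-1,0]$, and $|j|\lesssim\delta^{-5/8}$ on $[0,x_\delta]$. Hence
\begin{equation}\label{qsmall}
|q|\lesssim u(1+|\log u|)+\delta^{3/8}\qquad\text{on }[-1,x_\delta].
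\end{equation}

Next, compare $w$ with the translation mode. Put $\tilde w=w+w_0(0)u'$. Since $u''=(1-K/u)u'$ and $|u'|\le1$,
\begin{equation}\label{wt}
\tilde w'=-\frac Ku(\tilde w-q)+O(1)\qquad\text{on }[-1,x_\delta].
\end{equation}
For fixed small $h>0$, $\tilde w(-h)\to w_0(-h)-w_0(0)e^{-h}=O(h)$. As $K/u>0$, \eqref{qsmall} and \eqref{wt} give
\begin{equation}\label{wt2}
\limsup_{\delta\to0}\ \sup_{[-h,x_\delta]}|\tilde w|\lesssim h|\log h|.
\end{equation}
In particular, $\tilde w\to0$ uniformly on $[0,x_\delta]$. Since $u'(x_\delta)\to0$, we get $w(x_\delta)\to0$.

On $[0,x_\delta]$ we have $K/u\gtrsim1/\delta$. So \eqref{wt} gives $|\tilde w|\le|\tilde w(0)|e^{-cx/\delta}+C\delta^{3/8}$ there, and
\[
\int_0^{x_\delta}\frac{\delta|\tilde w|}{u^2}\,dx\lesssim|\tilde w(0)|+\delta^{1/4}\to0.
\]
On $[-1,0]$, the weight $\delta/u^2$ has bounded integral and concentrates at $0$. Thus $\int_{-1}^0\delta|\tilde w|u^{-2}dx\to0$ by \eqref{wt2}. Finally,
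\[
\int_{-1}^{x_\delta}\frac{\delta|u'|}{u^2}\,dx=\frac\delta{u(x_\delta)}-\frac\delta{u(-1)}\to1.
\]
So $\delta w/u^2$ is bounded in $L^1(-1,x_\delta)$, and its integral tends to $w_0(0)$. By \eqref{jeq}, the function $J=\sigma j$ solves
\[
J'=-\frac\sigma u(J-kv)+\Lambda^2\frac{\delta w}{u^2},\qquad J(-1)\to0.
\]
In view of \eqref{small}, $J(x_\delta)\to\Lambda^2w_0(0)$. Since $\sigma q/\delta=Ju/\delta$ and $u(x_\delta)/\delta\to1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-inst}, 1)]
By \eqref{char}, the eigenvalues of $\mathbb A_+=\mathbb A_\delta(+\infty)$ are the roots of the two equations
\[
(\gamma p_++\sigma+\delta z)(z^2-k^2)=(\Lambda+\sqrt\delta\,z)^2,\qquad \mu z^2-z=\frac\sigma\delta+\mu k^2.
\]
For small $\delta$, the cubic has two real roots tending to $\pm\sqrt{k^2+\Lambda^2/\gamma}$, and a third one asymptotic to $-\gamma/\delta$. The quadratic has one root of each sign. So there are three negative eigenvalues and two positive ones,
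\[
z_1\to\sqrt{k^2+\Lambda^2/\gamma},\qquad z_2\sim\delta^{-1/4}.
\]
Substitution in \eqref{ode} shows that left eigenvectors for $z_1$ and $z_2$ are given by
\begin{align*}
\mathbf l_1\yv&=\frac\sigma\delta q+kT-z_1N-\mu kz_1v+(z_1^2-k^2)(w-q)+2z_1q,\\
\mathbf l_2\yv&=v+\frac{z_2(v-T)+k(N-q)}{\sigma/\delta+\mu k^2}=v+O(\delta^{1/4})|\yv|.
\end{align*}
By \eqref{layers}, $|\mathbb A_\delta(x)-\mathbb A_+|\lesssim\delta^{-1}e^{-x/(3\delta)}$ for $x\ge0$. For $\yv$ in the span of $\yv_\delta^1,\yv_\delta^2$, define
\[
\omega_i(\yv)=\mathbf l_i\yv(x_\delta)+\int_{x_\delta}^\infty e^{-z_i(x-x_\delta)}\,\mathbf l_i(\mathbb A_\delta-\mathbb A_+)\yv\,dx,\qquad i=1,2.
\]
By the growth bound in Lemma \ref{Lem-thin}, the forcing $(\mathbb A_\delta-\mathbb A_+)\yv$ decays exponentially. Variation of constants then shows that $\yv$ decays exponentially at $+\infty$ if $\omega_1(\yv)=\omega_2(\yv)=0$.

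For $\yv=\yv_\delta^1,\yv_\delta^2$, the integrals above are $O(\delta^{-1/2}\exp(-\delta^{-1/8}/3))$. Hence Lemma \ref{Lem-thin} gives
\[
\omega_1(\yv_\delta^1)\to\mathcal D(\Lambda),\qquad \omega_2(\yv_\delta^1)\to0,\qquad \omega_1(\yv_\delta^2)=O(1),\qquad \omega_2(\yv_\delta^2)\to1.
\]
The determinant $\det(\omega_i(\yv_\delta^n))_{i,n=1,2}$ is real and continuous in $\Lambda$, and it converges uniformly to $\mathcal D(\Lambda)$. By \eqref{signs}, for small $\delta$ and every $k\in[6,7]$, it vanishes at some $\Lambda\in(\Lambda_1,\Lambda_2)$. For this $\Lambda$, \eqref{ode} has a nonzero solution that decays exponentially at both ends. So $\sigma=\sqrt\delta\,\Lambda>0$ is an eigenvalue. In the original units it equals $\Lambda\mb\sqrt{u_-u_+}/\nu$.
\end{proof}

\subsection{Nonlinear instability}

\begin{proof}[Proof of Theorem \ref{Thm-inst}, 2)]
We use the bootstrap argument of \cite{GS}. By Lemma \ref{Lem-sharp}, there is a transverse eigenvalue $\sigma$ with largest real part $\omega>0$. Let $e^{ik\cdot x_\perp}\hat W$ be an eigenfunction, and put $W_1(t)=\re(e^{\sigma t+ik\cdot x_\perp}\hat W)$.

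We first bound the semigroup on zero modes. Write $f\in H^1(\R)$ as $f=f^1+Z'$, with $\norm{f^1}_{H^3}+\norm Z_{H^2}\lesssim\norm f_{H^1}$. Then
\[
\cT(t)f=f^1-\int_0^t\cT(\tau)(\cA f^1)'d\tau+\cT(t)Z',
\]
so $\norm{\cT(t)}_{H^1\to H^1}\lesssim1+t$ by Lemma \ref{Lem-anti}. The planar transverse velocity solves $\rb\p_t\zeta_\perp+\mb\p_1\zeta_\perp=\mu\p_1^2\zeta_\perp$. It is bounded in $L^2$ by the energy identity, and in $H^1$ by Lemma \ref{Lem-damp}. With Lemma \ref{Lem-sharp}, we obtain
\begin{equation}\label{growth}
\norm{e^{tL}}_{H^1(\Omega)\to H^1(\Omega)}\lesssim e^{3\omega t/2}.
\end{equation}

Write $W_1(0)=(\phi^1,\zeta^1)$ and take $Q=(\phi^1,\rb\zeta^1+\phi^1\uvb)$. The perturbation $W=(\rho-\rb,\uv-\uvb)$ satisfies $W(0)=\e W_1(0)+O(\e^2)$ in $H^3$. It solves \eqref{W} with $\Ut=\Ub$, $X=0$ and $\cS=0$. By \eqref{N},
\[
\norm{(\p_t-L)W}_{H^1}\lesssim\norm W_{H^3}^2,\qquad \norm\cN_{3,2}\lesssim\norm W_{H^3}\norm W_{3,4}.
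\]
Let $A$ be large, let $\kappa\le A^{-2}$ be small, and define $t_\e$ by $\e e^{\omega t_\e}=\kappa$. Suppose that $\norm W_{H^3}\le A\e e^{\omega t}$ on an interval $[0,t']\subset[0,t_\e]$. Duhamel's formula and \eqref{growth} give
\begin{equation}\label{close}
\norm{W(t)-\e W_1(t)}_{H^1}\le CA^2\e^2e^{2\omega t}
\end{equation}
on that interval. Lemma \ref{Lem-damp} with $s=3$ then gives $\norm W_{H^3}\le C_1\e e^{\omega t}$, with $C_1$ independent of $A$ and $\kappa$. Take $A=2C_1$. By continuity, the solution exists and \eqref{close} holds up to $t_\e$.

At time $t_\e$, the $k$-th transverse Fourier coefficient of $W$ has $L^\infty(\R)$ norm at least $\frac\kappa2\norm{\hat W}_{L^\infty}-CA^2\kappa^2$. For small $\kappa$, this is a positive number independent of $\e$. It is a lower bound for $\norm{W^\sharp(t_\e)}_{L^\infty}=\norm{(\rho^\sharp,\uv^\sharp)(t_\e)}_{L^\infty}$.
\end{proof}

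\appendix
\section{Errors of the ansatz}

We prove Lemma \ref{Lem-E}. Its assertions are invariant under translation, so we use the original coordinates. Write $\Ub_X=\Ub(x_1-X)$ and $F_i^\pm=F_i[U_\pm+P_\pm]$. Since $U_\pm+P_\pm$ solve \eqref{NS},
\begin{equation}\label{Eform}
E=-\p_t\Theta-\sum_i\p_i\big(F_i[\Ub_X+\cB]-(1-\chi)F_i^--\chi F_i^+\big)-\chi'(F_1^+-F_1^-).
\end{equation}
Let $E_d$ be this expression with $P_\pm$ replaced by $0$ and $\Theta$ unchanged, and let $E_p=E-E_d$.

\vspace{.2cm}

1) As $F_1[\Ub_X]=F_1[U_\pm]$ is constant,
\begin{equation}\label{Ed}
E_d=-\big(\p_t\Theta+\p_1F_1[U_++\Theta]\big)-\p_1\big(F_1[\Ub_X+\Theta]-F_1[\Ub_X]-F_1[U_++\Theta]+F_1[U_+]\big).
\end{equation}
It is planar and has no transverse components. The quadratic and viscous terms of $F_1[U_++\theta\rv_2]$ are, to leading order,
\[
\Big(0,\ \frac{(\gamma+1)c_+^2}{2\rho_+}\theta^2-\frac{\nu c_+}{\rho_+}\p_1\theta\Big)=\vartheta(\rv_2-\rv_1).
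\]
Taylor's formula therefore gives
\[
F_1[U_++\Theta]=F_1[U_+]+a_2\theta\rv_2-\frac{a_1\vartheta}{2c_+}\rv_1+\vartheta(\rv_2-\rv_1)+\mathcal O,
\]
where $|\p_1^j\mathcal O|\lesssim\e(1+t)^{-(3+j)/2}e^{-cy^2}$. By \eqref{burgers} and $a_2=a_1+2c_+$, the first bracket in \eqref{Ed} equals
\[
-\frac1{2c_+}(\p_t+a_2\p_1)\vartheta\,\rv_1+\p_1\mathcal O.
\]
This function and its derivatives are $O(\e(1+t)^{-2}e^{-cy^2})$.

Each term of the second bracket contains a factor $\Ub_X-U_+$ and a factor $\Theta$, or derivatives of them. Since $|X|\le a_2t/2$ and $\Theta$ is centered at $a_2(1+t)$, these products are $O(\e e^{-ct-c|x_1|})$. The bound on $E_d$ follows.

\vspace{.2cm}

2) For $x_1>1+|X|$,
\[
E_p=-\sum_i\p_i\big(F_i[\Ub_X+\Theta+P_+]-F_i[\Ub_X+\Theta]-F_i[U_++P_+]+F_i[U_+]\big).
\]
Each term contains a factor $P_+$ and a factor $\Ub_X+\Theta-U_+$, or derivatives of them. The region $x_1<-1-|X|$ is analogous. In between, each term contains a factor $P_\pm$ or a derivative of it. By Lemma \ref{Lem-per}, $E_p$ and its derivatives up to order two are bounded by
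\[
C\e e^{-ct}\big(\mathbf 1_{\{|x_1|\le1+|X|\}}+e^{-c|x_1-X|}+e^{-cy^2}\big).
\]
The first component has no viscous term, so the same holds for its third derivatives. The $L^1$ and $L^2$ norms of the bracket are $O(1+t)$. This proves the bound on $E_p$, with a smaller $c$.

\vspace{.2cm}

3) The divergence term in \eqref{Eform} has zero integral over $\Omega$, and $\int\Theta(t)\,dx_1\to M\rv_2$ as $t\to\infty$. For the last term of \eqref{Eform}, put
\[
h_\pm(x_1)=\int_0^\infty\big(F_1^\pm-F_1[U_\pm]\big)^\parallel dt.
\]
The conservation laws give $h_\pm'=P_0^\parallel$. Hence $h_+-h_-$ is constant, and so it equals its average over a period, which is $(0,\cJ)$. Since $\int\chi'=1$ and $Y(0)=Q_0^\parallel-\Theta(0)$, the left side of \eqref{mass} equals
\[
\int_\Omega(\phi_0,\psi_{01})\,dx-M\rv_2-(0,\cJ).
\]
By \eqref{MX}, this is $-X_\infty(\jump\rho,0)$. \qed

\begin{thebibliography}{99}

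\bibitem{Cop} Coppel, W. A.: \emph{Dichotomies in Stability Theory}. Lecture Notes in Math. \textbf{629}, Springer (1978)

\bibitem{EN} Engel, K.-J., Nagel, R.: \emph{One-Parameter Semigroups for Linear Evolution Equations}. Grad. Texts in Math. \textbf{194}, Springer (2000)

\bibitem{G} Goodman, J.: Nonlinear asymptotic stability of viscous shock profiles for conservation laws. \emph{Arch. Ration. Mech. Anal.} \textbf{95}, 325--344 (1986)

\bibitem{GS} Guo, Y., Strauss, W. A.: Instability of periodic BGK equilibria. \emph{Comm. Pure Appl. Math.} \textbf{48}, 861--894 (1995)

\bibitem{HH} He, L., Huang, F.: Nonlinear stability of large amplitude viscous shock wave for general viscous gas. \emph{J. Differential Equations} \textbf{269}, 1226--1242 (2020)

\bibitem{HX} Huang, F., Xu, L.: Nonlinear stability of planar shock waves for the Navier--Stokes--Fourier equations in $\R^3$. arXiv:2611.11383 (2026)

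\bibitem{HXY} Huang, F., Xu, L., Yuan, Q.: Asymptotic stability of planar rarefaction waves under periodic perturbations for 3-d Navier--Stokes equations. \emph{Adv. Math.} \textbf{404}, 108452 (2022)

\bibitem{HY} Huang, F., Yuan, Q.: Stability of large-amplitude viscous shock under periodic perturbation for 1-d isentropic Navier--Stokes equations. \emph{Comm. Math. Phys.} \textbf{387}, 1655--1679 (2021)

\bibitem{Hum} Humpherys, J.: Spectral stability for strong ideal-gas shock layers. arXiv:2610.22660 (2026)

\bibitem{HLaZ} Humpherys, J., Lafitte, O., Zumbrun, K.: Stability of isentropic Navier--Stokes shocks in the high-Mach number limit. \emph{Comm. Math. Phys.} \textbf{293}, 1--36 (2010)

\bibitem{HLyZ} Humpherys, J., Lyng, G., Zumbrun, K.: Multidimensional stability of large-amplitude Navier--Stokes shocks. \emph{Arch. Ration. Mech. Anal.} \textbf{226}, 923--973 (2017)

\bibitem{Liu} Liu, T.-P.: Nonlinear stability of shock waves for viscous conservation laws. \emph{Mem. Amer. Math. Soc.} \textbf{56}, no. 328 (1985)

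\bibitem{Majda} Majda, A.: The stability of multi-dimensional shock fronts. \emph{Mem. Amer. Math. Soc.} \textbf{41}, no. 275 (1983)

\bibitem{MZ} Mascia, C., Zumbrun, K.: Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems. \emph{Arch. Ration. Mech. Anal.} \textbf{172}, 93--131 (2004)

\bibitem{MN80} Matsumura, A., Nishida, T.: The initial value problem for the equations of motion of viscous and heat-conductive gases. \emph{J. Math. Kyoto Univ.} \textbf{20}, 67--104 (1980)

\bibitem{MN} Matsumura, A., Nishihara, K.: On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas. \emph{Japan J. Appl. Math.} \textbf{2}, 17--25 (1985)

\bibitem{SX} Szepessy, A., Xin, Z.: Nonlinear stability of viscous shock waves. \emph{Arch. Ration. Mech. Anal.} \textbf{122}, 53--103 (1993)

\bibitem{VY} Vasseur, A., Yao, L.: Nonlinear stability of viscous shock wave to one-dimensional compressible isentropic Navier--Stokes equations with density dependent viscous coefficient. \emph{Commun. Math. Sci.} \textbf{14}, 2215--2228 (2016)

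\bibitem{WW} Wang, T., Wang, Y.: Nonlinear stability of planar viscous shock wave to three-dimensional compressible Navier--Stokes equations. \emph{J. Eur. Math. Soc.}, doi:10.4171/JEMS/1486; arXiv:2204.09428

\bibitem{XYY} Xin, Z., Yuan, Q., Yuan, Y.: Asymptotic stability of shock profiles and rarefaction waves under periodic perturbations for 1-D convex scalar viscous conservation laws. \emph{Indiana Univ. Math. J.} \textbf{70}, 2295--2349 (2021)

\bibitem{Yuan} Yuan, Q.: Time-asymptotic stability of planar Navier--Stokes shocks with spatial oscillations. arXiv:2212.13414 (2022)

\bibitem{Z} Zumbrun, K.: Stability of large-amplitude shock waves of compressible Navier--Stokes equations. \emph{Handbook of Mathematical Fluid Dynamics}, Vol. III, 311--533, North-Holland (2004)

\end{thebibliography}
\end{document}
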